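\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Av}{\mathop{\mathbb{E}}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[Non-abelian Gauss sums and subconvexity]{On incomplete non-abelian Gauss sums and subconvexity for Rankin--Selberg $L$-functions}
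\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power saving over the convexity bound $q^{nm/4}$ for central values of Rankin--Selberg $L$-functions on $\GL_n \times \GL_m$ over $\QQ$ of squarefree principal level $q$. The degrees $n$ and $m$ are arbitrary, both representations may vary, and their tame ramification at $q$ is arbitrary. In particular, every fixed Rankin--Selberg $L$-function satisfies a subconvex bound under twists by characters of squarefree conductor. The proof rests on a Burgess type inequality, in operator norm, for incomplete non-abelian Gauss sums attached to a pair of representations of a finite general linear group. We obtain it by evaluating a non-abelian Jacobi sum in terms of Gauss sums.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two facts about a primitive Dirichlet character $\chi$ modulo $q$ govern the size of $L(1/2,\chi)$. The first concerns complete sums: the Fourier transform of $\chi$ is a Gauss sum times $\overline{\chi}$. It gives the functional equation and the convexity bound $q^{1/4+\eps}$. The second is due to Burgess \cite{Burgess}: sums of $\chi$ over intervals somewhat shorter than $q^{1/2}$ still cancel. It gives a power saving over the convexity bound.

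The first fact is well understood in higher rank. Kondo \cite{Kondo} evaluated the Gauss sum of an irreducible representation of a finite general linear group. Soudry, Ye and Zelingher \cite{SZ, YeZ, Zelingher} expressed the gamma factors of pairs of such representations through abelian Gauss sums. Yost-Wolff and Zelingher \cite{YZ} evaluated the non-abelian Jacobi sums of the doubling method. These sums are the finite field counterparts of the local factors of depth zero representations. In this paper we prove a higher rank version of the second fact, and deduce the corresponding bound for $L$-functions.

Let us recall what is known about such bounds. For $\GL_2$, and for $\GL_2\times\GL_2$ with one factor fixed, a long line of work including \cite{DFI} led to the theorem of Michel--Venkatesh \cite{MV}; see \cite{HY} for recent progress. Twists by characters of prime conductor were treated by Munshi \cite{Munshi} for $\GL_3$ (see \cite{Berta} for number fields) and by Sharma \cite{Sharma} for $\GL_3\times\GL_2$. In arbitrary rank, Nelson proved subconvexity in the spectral aspect for $\mathrm{U}_{n+1}\times\mathrm{U}_n$ \cite{Nelson1} and for standard $L$-functions \cite{Nelson2}. Yang \cite{Yang} treated the $t$-aspect for $\GL_{n+1}\times\GL_n$, allowing isobaric representations on the larger group. Marshall \cite{Marshall} and Hu--Nelson \cite{HN1, HN2} obtained non-archimedean analogs of Nelson's theorems. In these the varying ramification has positive depth, so that Lie algebra methods apply. Such methods are not available at prime level.

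Our main result concerns squarefree level and arbitrary degrees. Recall that an irreducible representation of $\GL_n(\QQ_p)$ has \emph{depth zero} if it has a non-zero vector fixed by the principal congruence subgroup $\Gamma(p)\subset\GL_n(\ZZ_p)$. Equivalently, its parameter is tamely ramified. All $L$-functions below are finite parts.

\begin{theorem}[proved in Section \ref{sec:global}]\label{thm:main}
For all $n,m\ge1$ there exists $\delta=\delta(n,m)>0$ with the following property. Let $q$ be squarefree, and let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL_n(\Ad_\QQ)$ and $\GL_m(\Ad_\QQ)$. Suppose that $\pi_p$ and $\pi'_p$ have depth zero for every $p\mid q$, and that the analytic conductors of $\pi$ and $\pi'$, with the factors at $p \mid q$ removed, are at most $B$. Then
$$L(1/2,\pi\times\pi')\ll_{n,m,B} q^{\frac{nm}{4}-\delta}.$$
\end{theorem}

The $q$-part of the conductor of $\pi\times\pi'$ divides $q^{nm}$. It equals $q^{nm}$ unless, for some $p \mid q$, the parameters of $\widetilde\pi_p$ and $\pi'_p$ share a character of inertia. Thus the bound is subconvex whenever the conductor does not drop. This includes supercuspidal and principal series ramification with arbitrary tame characters. Applying the theorem to $\pi\otimes\chi$ gives the following special case.

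\begin{corollary}\label{cor:twist}
For fixed unitary cuspidal $\pi$ and $\pi'$, and Dirichlet characters $\chi$ of squarefree conductor $q$,
$$L(1/2,\pi\times\pi'\times\chi)\ll_{\pi,\pi'}q^{\frac{nm}{4}-\delta}.$$
In particular, $L(1/2,\pi\times\chi)\ll_\pi q^{n/4-\delta}$ for every $n$.
\end{corollary}

The role of $\chi$ in Burgess's inequality is played by an operator valued function. Let $\tau_1$ and $\tau_2$ be irreducible generic representations of $\GL_N(\mathbb{F}_p)$. For a non-zero vector $v\in\mathbb{F}_p^N$, each of them contains one copy of the Kirillov representation of the stabilizer of $v$. Identifying these copies gives a partial isometry $T_v\colon\tau_1\to\tau_2$. For $N=1$ this is a multiplicative character. If $\tau_1$ and $\tau_2$ have disjoint cuspidal supports, its Fourier transform is the dual partial isometry times the gamma factor of the pair. For squarefree $q$ we take tensor products over $p\mid q$. We show in Theorem \ref{thm:burgess} that, when the supports are disjoint at every $p \mid q$,
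$$\Big\|\sum_{v\in\mathcal{C}}T_v\Big\|\ll|\mathcal{C}|\,q^{-\kappa}$$
for every box $\mathcal{C}\subset\ZZ^N$ with sides at least $q^{1/2-\kappa}$. Here $\kappa=\kappa(N)>0$.

The proof has three ingredients. The first is an exact formula. The operators $T_v$ do not commute, but on most of $\tau_1$ the Fourier transform of $y\mapsto T_y^*T_{y+h}$ is diagonalized by a subgroup $\GL_{N-1}$. By evaluating a non-abelian Jacobi sum, we show that its eigenvalues are traces of Frobenius on the middle exterior power of a hypergeometric sheaf of rank $2N$. The passage from Gauss sums to exterior powers follows Zelingher's computation of Bessel function values \cite{Zelingher}.

The second ingredient is Burgess's amplification, in the form with scalar multipliers used by Davenport--Lewis \cite{DaL}. The complete sums that it requires are controlled by their moments. The idea of deducing a stratification from moments is due to Xu \cite{Xu}; see also \cite{PX, FKMS}. We use the same idea to dispose of the part of $\tau_1$ on which we have no formula.

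The third ingredient is global. We write a power of $L(s,\pi\times\pi')$ as a $\GL_N\times\GL_N$ integral of two vector valued Eisenstein series. Eisenstein series are used to produce powers of an $L$-function in \cite{Nelson2, Yang} as well. Our integral needs no regularization, because $T_v$ annihilates the constant terms that would cause it to diverge. An orthogonality relation over the finite field (Lemma \ref{lem:subspaces}) shows that the cusps contribute little.

We do not treat powerful levels, a substantial drop of the conductor, or other number fields. The exponent $\delta$ is effective but very small, and we do not track the dependence on $B$.

The paper is organized as follows. Section \ref{sec:prelim} collects facts about generic representations, Gauss sums, hypergeometric sheaves and trace functions. In Section \ref{sec:local} we define the operators $T_v$, evaluate the Jacobi sum, and prove the Burgess type inequality. Section \ref{sec:global} contains the proof of Theorem \ref{thm:main}. Appendix \ref{app:box} proves the estimate for trace functions in boxes.

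\section{Preliminaries}\label{sec:prelim}

Fix $N\ge3$. Implied constants, and the word ``bounded'', may depend on $N$, on $\eps$, and on auxiliary parameters that are eventually chosen in terms of $N$. The value of $\eps>0$ may change from line to line. We write $\Av$ for an average and $e(x)=e^{2\pi ix}$. We often use the fact that a product of bounded factors over $p\mid q$ is $O(q^\eps)$.

\subsection{Generic representations}\label{subsec:generic}

Let $k=\mathbb{F}_p$, let $k_d$ be its extension of degree $d$, and let $\psi$ be a non-trivial additive character of $k$. Let $G=\GL_N(k)$ and let $U$ be its upper unipotent subgroup, to which we extend $\psi$ as usual. Let $V$ be the space of row vectors and $V^*$ the space of column vectors of length $N$. We write $G_v$ and $G_\zeta$ for the stabilizers of $v\in V$ and $\zeta\in V^*$. The mirabolic subgroup is $P=G_{e_N}$.

The Gelfand--Graev representation $\cG=\cG_N=\Ind_U^G\psi$, with norm $\sum_{U\backslash G}|u|^2$, is the multiplicity free sum of the irreducible generic representations $\tau$. We regard each $\tau$ as a subspace of $\cG$. We write $Q_\tau$ for the orthogonal projection onto it, $\omega_\tau$ for its central character, and $J_\tau$ for its Bessel function. Then
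$$J_\tau(g)=\Av_{x\in U}\overline{\psi(x)}\tr\tau(gx),\qquad (Q_\tau u)(g)=\mu(\tau)\sum_{x\in U\backslash G}J_\tau(gx^{-1})u(x),$$
where $\mu(\tau)=\dim\tau/[G:U]$. We have $\dim\tau=p^{N(N-1)/2}(1+O(1/p))$. Generic representations correspond to monic polynomials of degree $N$ with non-zero constant term, and the cuspidal support corresponds to the irreducible factors. See \cite[Section 2]{Zelingher} for these facts. We call two generic representations, possibly of different groups, \emph{disjoint} if their cuspidal supports have no common member.

For $v\in V$ and $\zeta\in V^*$, let $M_v$ and $\widehat M_\zeta$ be the operators on $\cG$ of multiplication by the indicator functions of $\{g : e_Ng=v\}$ and $\{g : g\zeta={}^te_1\}$. Thus $M_0=\widehat M_0=0$. For $v\neq0$ the space $M_v\cG$ is an irreducible representation of $G_v$, the \emph{Kirillov representation}. It occurs once in each generic $\tau$, and $M_vQ_\tau M_v=\mu(\tau)M_v$. The same holds for $\widehat M_\zeta$. Hence
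$$K_v=\mu(\tau)^{-1}Q_\tau M_vQ_\tau,\qquad \widehat K_\zeta=\mu(\tau)^{-1}Q_\tau\widehat M_\zeta Q_\tau$$
are orthogonal projections on $\tau$.

For a subspace $W\subset V$, let $U_W$ be the group of elements acting trivially on $W$ and on $V/W$. Let $E_W$ be the orthogonal projection of $\tau$ onto its $U_W$-fixed vectors. In particular $E_0=E_V=1$.

\begin{lemma}\label{lem:mirabolic}
Let $\tau,\tau_1,\tau_2$ be generic representations of $G$.
\begin{enumerate}[(a)]
\item We have $K_vE_W=0$ if $v\in W\ne V$, and $1-K_v\le\sum_{v\in W\ne V}E_W$. Dually, $\widehat K_\zeta E_W=0$ if $0\ne W\subset\zeta^\perp$, and $1-\widehat K_\zeta\le\sum_{0\ne W\subset\zeta^\perp}E_W$.
\item We have $\|\sum_WE_W\|\ll1$.
\item If $\tau_1$ and $\tau_2$ are disjoint, every $G_\zeta$-map $\tau_1\to\tau_2$ is a multiple of $Q_{\tau_2}\widehat M_\zeta Q_{\tau_1}$.
\item A generic representation $\rho$ of $\GL_{N-1}(k)\subset P$ that is disjoint from $\tau$ occurs exactly once in $\tau$, and it lies in $K_{e_N}\tau$.
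\end{enumerate}
\end{lemma}

\begin{proof}
By the theory of derivatives \cite[Section 13]{Zelevinsky}, the other irreducible representations of $P$ are the $I(\sigma)=\Ind_{\GL_j\cdot U}^P(\sigma\otimes\psi_j)$ with $1\le j<N$. Here $\sigma$ is an irreducible representation of the upper left block $\GL_j(k)$, and $\psi_j$ is the generic character of the lower right block of $U$ of size $N-j$. If $I(\sigma)$ occurs in $\tau$, the cuspidal support of $\sigma$ is part of that of $\tau$. The dual of this statement gives (c).

On $\GL_{N-1}(k)$, the Kirillov representation restricts to $\cG_{N-1}$, and $I(\sigma)$ restricts to the representation parabolically induced from $\sigma\otimes\cG_{N-1-j}$. This gives (d).

The space $I(\sigma)$ is an orthogonal sum, over the subspaces $W\ni e_N$ of dimension $N-j$, of spaces fixed by $U_W$. The Kirillov representation has no such fixed vectors. This gives (a).

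Finally, the sum of the $E_W$ with $\dim W=j$ is a scalar. There are $O(p^{j(N-j)})$ terms, and each has rank $O(p^{\binom j2+\binom{N-j}2})$. Taking traces gives (b).
\end{proof}

\subsection{Gauss sums}\label{subsec:gauss}

Let $A=\prod A_i$ be an \'etale $k$-algebra, written as a product of fields, and let $\alpha=(\alpha_i)$ be a character of $A^\times$. Put
$$g(\alpha)=\prod_i\Big(-|A_i|^{-1/2}\sum_{x\in A_i^\times}\alpha_i(x)\psi(\tr x)\Big).$$
Given a second pair $(B,\beta)$, let $\alpha\otimes\beta$ be the character of $(A\otimes B)^\times$ obtained from the two norm maps. A pair $(A,\alpha)$ with $\dim A=j$ determines a Lusztig series of $\GL_j(k)$. We write $\tau(\alpha)$ for its generic member.

For generic representations $\tau$ of $G$ and $\rho$ of $\GL_j(k)$, define
$$\gamma(\tau,\rho)=\begin{cases}\displaystyle p^{-N/2}\sum_{x\in U\backslash G}\overline{J_\tau(x)}J_\rho(x)\psi(x_{N1}) & j=N,\\[3ex]
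\displaystyle\sum_{y\in U_{N-1}\backslash\GL_{N-1}(k)}J_\tau\begin{pmatrix}0&1\\y&0\end{pmatrix}\overline{J_\rho(y)} & j=N-1.\end{cases}$$
This is the normalized gamma factor of $\tau\times\rho^\vee$. The next result combines the Bessel function formula and the multiplicativity theorem of \cite{SZ} with the cuspidal computation of \cite{YeZ}; see \cite[Section 2]{Zelingher}. It does not require disjointness.

\begin{theorem}[Soudry, Ye, Zelingher]\label{thm:gauss}
There are signs $\epsilon_0,\epsilon_1,\epsilon_2$, depending only on $N$ and $j$, such that for $\tau=\tau(\alpha)$ and $\rho=\tau(\beta)$,
$$\gamma(\tau,\rho)=\epsilon_0\,\omega_\tau(\epsilon_1)\,\omega_\rho(\epsilon_2)\,g(\alpha^{-1}\otimes\beta).$$
\end{theorem}

By the Hasse--Davenport relation, the right hand side depends only on the two Lusztig series. In particular $|\gamma(\tau,\rho)|^2=p^{-i}$ for an integer $0\le i\le N^2$, and $i=0$ exactly when $\tau$ and $\rho$ are disjoint.

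The expansion of $\cG$ in Deligne--Lusztig characters \cite[Theorem 10.7]{DL}, together with their dimension formula, gives for every function $F$ on generic representations
\begin{equation}\label{eq:plancherel}
\sum_\tau\mu(\tau)F(\tau)=\sum_{\lambda\vdash N}\frac1{z_\lambda}\Av_\theta F(\tau(\theta)).
\end{equation}
Here $\theta$ runs over the characters of $\prod_ik_{\lambda_i}^\times$, and $z_\lambda$ is the order of the centralizer of a permutation of cycle type $\lambda$.

\subsection{Hypergeometric sheaves}

Let $(A,\alpha)$ and $(B,\beta)$ have dimensions $2N$ and $2N-1$. Over a splitting field they become lists of $2N$ and $2N-1$ characters. Suppose that no character in the first list is inverse to one in the second. We use the following results of Katz \cite[Theorems 8.4.2 and 8.11.2]{Katz}.

\begin{theorem}[Katz]\label{thm:katz}
There is a lisse sheaf $\cH$ on $\mathbb{G}_{m,k}$, of rank $2N$ and pure of weight $0$, such that for $c\in k^\times$ and $d\ge1$,
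$$\tr(\Fr_c^d\mid\cH)=p^{-d(2N-1)}\sum_{\mathrm{N}x/\mathrm{N}y=c}(\alpha\otimes1)(x)\,(\beta\otimes1)(y)\,\psi(\tr x+\tr y).$$
Here $x\in(A\otimes k_d)^\times$ and $y\in(B\otimes k_d)^\times$, the norms are taken to $k_d$, and the traces to $k$.

The sheaf is tame at $0$, with characters the list $\alpha$. At $\infty$ it is the sum of a tame part, with characters the list $\beta^{-1}$, and a character of Swan conductor $1$. If $p$ exceeds a constant $p_0(N)>2N$, its geometric monodromy group contains $\SL_{2N}$.
\end{theorem}

Katz states this for split algebras. In general $\cH$ is the direct image with compact supports suggested by the formula, and it is geometrically isomorphic to the split one.

\subsection{Trace functions}\label{subsec:trace}

We say that a function $k^D\to\mathbb{C}$ has \emph{bounded complexity} if it is a linear combination of boundedly many trace functions of mixed $\ell$-adic complexes on $\mathbb{A}^D_k$ whose complexity, in the sense of \cite{QST}, is bounded independently of $p$. The coefficients are arbitrary complex numbers. By the continuity of the six operations \cite{QST}, this class is closed under sums, products, polynomial substitutions of bounded degree, and summation over a variable.

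The class contains $\psi$. It also contains the character of $\tau$, extended by zero to all matrices. Indeed, this character is a combination of at most $N!$ Deligne--Lusztig characters. For large $p$ each of these is, up to sign, the trace function of a complex which is geometrically the direct image of a Kummer sheaf under the Grothendieck--Springer map \cite{Lusztig}. For bounded $p$ every function is in the class. It follows that $J_\tau$ has bounded complexity.

The following estimate is proved in Appendix \ref{app:box}. Here $\|f\|_u=(\Av|f|^u)^{1/u}$.

\begin{proposition}\label{prop:box}
Let $q$ be squarefree, and for $p\mid q$ let $f_p\colon\mathbb{F}_p^D\to\mathbb{C}$ have bounded complexity. Let $\mathcal{C}\subset\ZZ^D$ be a product of arithmetic progressions, each of length at least $H$ and with a common difference $a$ satisfying $(a,q)\le g$. Then for every $u\ge2$,
$$\Av_{x\in\mathcal{C}}\prod_{p\mid q}|f_p(x)|\ll q^\eps\Big(g+\frac{q^{1/u}}H\Big)^D\prod_{p\mid q}\|f_p\|_u.$$
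\end{proposition}

\section{Incomplete non-abelian Gauss sums}\label{sec:local}

\subsection{Definition}

Let $\tau_1,\tau_2$ be generic representations of $G$. Write $Q_i=Q_{\tau_i}$, $\mu_i=\mu(\tau_i)$ and $\omega=\omega_{\tau_1}\omega_{\tau_2}^{-1}$. For $v\in V$ define
$$T_v=(\mu_1\mu_2)^{-1/2}Q_2M_vQ_1\colon\tau_1\to\tau_2.$$
For $g\in G$ and $a\in k^\times$ we have
\begin{equation}\label{eq:T}
T_v^*T_v=K_v,\qquad T_vT_v^*=K_v,\qquad T_{vg}=\tau_2(g)^{-1}T_v\tau_1(g),\qquad T_{av}=\omega(a)T_v.
\end{equation}
In the rest of Section \ref{sec:local}, we assume that $\tau_1$ and $\tau_2$ are disjoint.

Put $\Psi_\zeta=\sum_v\psi(v\zeta)M_v$. For arbitrary generic $\tau,\tau'$ we have
\begin{align}
\widehat M_\zeta Q_{\tau'}\Psi_\zeta Q_\tau&=p^{N/2}\mu(\tau')\gamma(\tau',\tau)\,\widehat M_\zeta Q_\tau,\label{eq:fe1}\\
Q_\tau\Psi_\zeta Q_{\tau'}\widehat M_\zeta&=p^{N/2}\mu(\tau')\gamma(\tau,\tau')\,Q_\tau\widehat M_\zeta.\label{eq:fe2}
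\end{align}
To see \eqref{eq:fe1}, we may take $\zeta={}^te_1$. Both sides lie in the one-dimensional space of $G_\zeta$-maps $\tau\to\widehat M_\zeta\cG$. They agree when applied to $J_\tau$ and evaluated at $1$. The same argument with $\Psi_{-\zeta}$ gives the adjoint of \eqref{eq:fe2}.

By Lemma \ref{lem:mirabolic}(c) and \eqref{eq:fe1}, the complete Gauss sum is
\begin{equation}\label{eq:fe3}
Q_2\Psi_\zeta Q_1=p^{N/2}\gamma(\tau_2,\tau_1)\,Q_2\widehat M_\zeta Q_1.
\end{equation}
This is Piatetski-Shapiro's functional equation for the pair.

\subsection{A non-abelian Jacobi sum}

Consider the $G$-equivariant operator on $\cG$
$$\mathcal{J}=\sum_{y,h\in V}M_yQ_2M_{y+h}Q_1M_h.$$
For $N=1$ its eigenvalues are multiples of classical Jacobi sums. Put $\gamma_0=\omega(-1)\gamma(\tau_2,\tau_1)$, which has absolute value $1$.

\begin{proposition}\label{prop:jacobi}
The operator $\mathcal{J}$ acts on every generic $\tau$ by the scalar
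$$p^{N/2}\mu_1\mu_2\,\gamma_0\,\gamma(\tau_1,\tau)\,\gamma(\tau,\tau_2).$$
\end{proposition}

\begin{proof}
By orthogonality of characters and \eqref{eq:fe3},
$$\mathcal{J}=p^{-N}\sum_\zeta\Psi_\zeta Q_2\Psi_{-\zeta}Q_1\Psi_\zeta=p^{-N/2}\gamma_0\sum_\zeta(\Psi_\zeta Q_2\widehat M_\zeta)(\widehat M_\zeta Q_1\Psi_\zeta).$$
Multiply by $Q_\tau$ on both sides, apply \eqref{eq:fe1} and \eqref{eq:fe2}, and use $\sum_\zeta\widehat M_\zeta=1$.
\end{proof}

\subsection{Computation of the autocorrelation}

For $h\in V$ and $\zeta\in V^*$, define an operator on $\tau_1$ by
$$X(h,\zeta)=p^{-N/2}\sum_{y\in V}\psi(y\zeta)\,T_y^*T_{y+h}.$$
It commutes with $G_h\cap G_\zeta$. If $h\zeta\ne0$, this group is conjugate to $\GL_{N-1}(k)$.

Call a generic representation $\rho$ of $\GL_{N-1}(k)$ \emph{good} if it is disjoint from $\tau_1$. By Lemma \ref{lem:mirabolic}(d), when $h\zeta\neq 0$ the operator $X(h,\zeta)$ acts by a scalar on the component of $\tau_1$ of good type $\rho$. By equivariance this scalar depends only on $c=h\zeta$ and $\rho$. We denote it by $x(c,\rho)$, and set $x(0,\rho)=0$.

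Write $\tau_i=\tau(\alpha_i)$ and $\rho=\tau(\alpha_\rho)$. For good $\rho$, the characters $\alpha=\alpha_1^{-1}\times\alpha_1^{-1}$ and $\beta=\alpha_2\times\alpha_\rho$ satisfy the hypothesis of Theorem \ref{thm:katz}. Let $\cH_\rho$ be the corresponding sheaf.

\begin{theorem}\label{thm:exact}
There is a sign $\epsilon$ depending only on $N$ such that, for good $\rho$ and $c\in k^\times$,
$$x(c,\rho)=u_\rho\,\omega_{\tau_1}(c)\tr\big(\Fr_{\epsilon c}\mid\wedge^N\cH_\rho\big),$$
where $|u_\rho|=1$ and $u_\rho$ is independent of $c$.
\end{theorem}

\begin{proof}
From the definitions, $X(h,\zeta)M_h=p^{-N/2}(\mu_1\mu_2)^{-1}Q_1\Psi_\zeta\mathcal{J}M_h$. Proposition \ref{prop:jacobi} and \eqref{eq:fe1} give
\begin{equation}\label{eq:XM}
\widehat M_\zeta X(h,\zeta)M_h=p^{N/2}\mu_1\gamma_0\sum_\tau\gamma(\tau_1,\tau)^2\gamma(\tau,\tau_2)\,\widehat M_\zeta Q_\tau M_h.
\end{equation}
Take $h=e_N$ and $\zeta=c\,{}^te_N$. Identify $M_h\cG$ and $\widehat M_\zeta\cG$ with $\cG_{N-1}$ by restricting functions to the matrices $\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&c^{-1}\\y&0\end{smallmatrix}\right)$, respectively. Applying $\widehat M_\zeta Q_\tau M_h$ to $J_\rho$ and evaluating at $y=1$, we find that it acts on any generic $\rho$ by
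\begin{equation}\label{eq:MQM}
\mu(\tau)\,\omega_\tau(c)^{-1}\omega_\rho(c)\,\gamma(\tau,\rho).
\end{equation}
On good $\rho$, the left hand side of \eqref{eq:XM} equals $x(c,\rho)\widehat M_\zeta Q_1M_h$. Therefore
$$x(c,\rho)=\frac{\gamma_0\,\omega_{\tau_1}(c)}{\gamma(\tau_1,\rho)}\,p^{N/2}\sum_\tau\mu(\tau)\gamma(\tau_1,\tau)^2\gamma(\tau,\tau_2)\gamma(\tau,\rho)\,\omega_\tau(c)^{-1}.$$

Now apply Theorem \ref{thm:gauss} and \eqref{eq:plancherel}. Up to a sign independent of $c$, the sum over $\tau$ is $\sum_\lambda z_\lambda^{-1}\prod_ia_{\lambda_i}$, where
$$a_d=\Av_\theta\, g(\alpha\otimes\theta)\,g(\beta\otimes\theta^{-1})\,\theta(\epsilon c)^{-1}$$
and $\theta$ runs over the characters of $k_d^\times$.

Let $\epsilon'$ be the sign of Frobenius acting on the $4N-1$ geometric points of $A\times B$. The minus signs in the two Gauss sums, one for each cycle of $\Fr^d$, multiply to $-(\epsilon')^d$. Opening the Gauss sums and averaging over $\theta$ gives
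$$a_d=-(\epsilon')^dp^{-d/2}\tr(\Fr_{\epsilon c}^d\mid\cH_\rho).$$
The theorem follows from Newton's identity $\sum_{\lambda\vdash N}z_\lambda^{-1}\prod_i(-\tr F^{\lambda_i})=(-1)^N\tr\wedge^NF$.
\end{proof}

The next lemma is a standard application of monodromy to sums of products; compare \cite{FKM}.

\begin{lemma}\label{lem:independence}
Let $p>p_0(N)$.
\begin{enumerate}[(a)]
\item For good $\rho$ we have $\Av_{c\in k}|x(c,\rho)|^2=1+O(p^{-1/2})$.
\item There is an equivalence relation on the pairs $(c,\rho)$, with $c\neq0$ and $\rho$ good, whose classes have bounded size and which has the following property. If one of $(c_1,\rho_1),\dots,(c_{2t},\rho_{2t})$ is equivalent to none of the others, then
$$\Av_{b\in k}\prod_{j=1}^tx(bc_j,\rho_j)\overline{x(bc_{t+j},\rho_{t+j})}\ll_tp^{-1/2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaves below have bounded rank and slopes at most $1$, so their Betti numbers are bounded. Part (a) follows from Deligne's theorem \cite{Deligne}, since $\wedge^N$ is an irreducible representation of $\SL_{2N}$.

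Let $\cH_{c,\rho}$ be the pullback of $\cH_\rho$ by $b\mapsto\epsilon cb$. Call $(c',\rho')$ equivalent to $(c,\rho)$ if $\cH_{c',\rho'}$ is geometrically a twist of $\cH_{c,\rho}$, or of its dual, by a rank one lisse sheaf $\mathcal{L}$. Such an $\mathcal{L}$ is tame at $0$. It is tame at $\infty$ because the wild parts have rank one. So it is a Kummer sheaf. The characters at $0$ depend only on $\tau_1$, which leaves boundedly many choices for $\mathcal{L}$. Given $\mathcal{L}$, the tame characters at $\infty$ determine $\rho'$, and then the wild character determines $c'$. Hence the classes have bounded size.

Suppose that $(c_j,\rho_j)$ is equivalent to none of the other pairs. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Katz}, the geometric monodromy group of $\bigoplus_i\cH_{c_i,\rho_i}$ contains a copy of $\SL_{2N}$ that acts in the standard way on the $j$th summand and trivially on the others. The factors $\omega_{\tau_1}(b)$ cancel in the product. So the product is the trace function of a pure sheaf of weight $0$ without geometric coinvariants, and Deligne's theorem gives (b).
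\end{proof}

\subsection{Moments}

If $h\zeta\ne0$ and $p>p_0(N)$, let $Y(h,\zeta)$ agree with $X(h,\zeta)$ on the good components of $\tau_1$ and vanish on their orthogonal complement. In all other cases let $Y(h,\zeta)=0$. Put $Z=X-Y$. Then
\begin{equation}\label{eq:YZ}
\|Y\|\ll1,\qquad\|Z\|\le p^{N/2},\qquad Y(ah,\zeta)=Y(h,a\zeta)\quad(a\in k).
\end{equation}

\begin{proposition}\label{prop:moments}
Let $s,t\ge1$ and $r=Nt$.
\begin{enumerate}[(a)]
\item The function $F(z)=\tr\big(Z(z_1)^*Z(z_2)\cdots Z(z_{2s-1})^*Z(z_{2s})\big)$ on $(V\times V^*)^{2s}$ has bounded complexity, and $\|F\|_2\ll p^{(N^2-s)/2}$.
\item There is a function $f$ on $k^{2r}$ of bounded complexity, with $\|f\|_{2t}\ll p^{-N/2}$, such that for every $h\in V$,
$$\Av_{\zeta\in V^*}Y(b_1h,\zeta)^*Y(b_2h,\zeta)\cdots Y(b_{2r-1}h,\zeta)^*Y(b_{2r}h,\zeta)=f(b)K_h.$$
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $p>p_0(N)$. Let $h\zeta\ne0$. By \eqref{eq:MQM}, the operator $K_h\widehat K_\zeta K_h$ acts on the $\rho$-component of $K_h\tau_1$ by $|\gamma(\tau_1,\rho)|^2$. Choose a polynomial $\varphi$ of bounded degree with $\varphi(1)=1$ that vanishes at $0,p^{-1},\dots,p^{-N^2}$. Then
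$$Y(h,\zeta)=1_{h\zeta\ne0}\,X(h,\zeta)\,\varphi(K_h\widehat K_\zeta K_h).$$
Thus $Y$, $Z$ and their adjoints have kernels on $G\times G$ that are built from $J_{\tau_1}$, $J_{\tau_2}$ and $\psi$ by boundedly many of the operations in Section \ref{subsec:trace}. So traces of words in these operators have bounded complexity.

(a) By Parseval's identity, $\Av_{h,\zeta}X^*X\le1$. Also $X^*X=Y^*Y+Z^*Z$. A proportion $1-O(1/p)$ of the generic $\rho$ are good, so $\sum_{\rho\text{ good}}\dim\rho=(1+O(1/p))\dim\tau_1$. By Lemma \ref{lem:independence}(a), the normalized trace of $\Av Y^*Y$ is $1+O(p^{-1/2})$.

The operators $\Av Z^*Z$ and $\Av ZZ^*$ commute with $G$, so they are scalars of size $O(p^{-1/2})$. Put $\mathcal{Z}=\Av\,(Z\otimes1)(1\otimes\overline Z)$. The Cauchy--Schwarz inequality gives
$$\|\mathcal{Z}\|\le\|\Av ZZ^*\|^{1/2}\|\Av Z^*Z\|^{1/2}\ll p^{-1/2}.$$
Hence $\|F\|_2^2=\tr(\mathcal{Z}^*\mathcal{Z})^s\ll p^{N^2-s}$.

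(b) The left hand side is supported on $K_h\tau_1$ and commutes with $G_h$, so it is a multiple of $K_h$. Taking traces, the multiple is
$$f(b)=\int\prod_{i=1}^r\overline{x(b_{2i-1}c,\rho)}\,x(b_{2i}c,\rho)\,d\nu(c,\rho),$$
where $\nu$ gives mass $\mu(\rho)/p\ll p^{-N}$ to each pair with $c\ne0$ and $\rho$ good. Interchanging the sums,
$$\|f\|_{2t}^{2t}=\int\Big|\Av_{b\in k}\prod_{j=1}^tx(bc_j,\rho_j)\overline{x(bc_{t+j},\rho_{t+j})}\Big|^{2r}d\nu^{2t}.$$
The tuples covered by Lemma \ref{lem:independence}(b) contribute $O(p^{-r})=O(p^{-Nt})$. Every other tuple meets at most $t$ equivalence classes, so these tuples have measure $O(p^{-Nt})$.
\end{proof}

\subsection{The Burgess type inequality}

Let $q$ be squarefree. For $p\mid q$ take the additive character $\psi_p$ of $\mathbb{F}_p$ determined by $\prod_p\psi_p(x)=e(x/q)$. Let $\tau_{1,p},\tau_{2,p}$ be disjoint generic representations of $\GL_N(\mathbb{F}_p)$. For $v\in\ZZ^N$ put $T_v=\bigotimes_{p\mid q}T_{v,p}$.

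\begin{theorem}\label{thm:burgess}
There exists $\kappa=\kappa(N)>0$ such that, for every box $\mathcal{C}\subset\ZZ^N$ with all sides at least $q^{1/2-\kappa}$,
$$\Big\|\Av_{v\in\mathcal{C}}T_v\Big\|\ll q^{-\kappa}.$$
\end{theorem}

\begin{proof}
Put
$$t=64N,\qquad r=Nt,\qquad\eta=\frac1{200N^2rt},\qquad\kappa=\frac\eta{N+3},$$
$$A=\lceil q^{1/2t}\rceil,\qquad H_0=\lfloor q^{1/2}\rfloor,\qquad H_1=\lceil q^{1/2-2/t}\rceil.$$
We may assume that $q$ is large. After subdividing $\mathcal{C}$, we may assume that its sides are at most $H_0$. Below $a,b,b'$ run over $[1,A]$, $h$ over $[1,H_1]^N$, and $\zeta$ over $[-H_0,H_0]^N$.

\emph{Step 1: shifting.} Let $u$ be a unit vector and let $S=\Av_{v\in\mathcal{C}}T_v$. Translating $\mathcal{C}$ by $abh$ changes $S$ by $O(1/A)$. A translated product of Fej\'er kernels gives a function $\Phi\ge0$ on $(\ZZ/q)^N$ such that
$$\Phi\ge1\text{ on }\mathcal{C},\qquad\Phi(v)=\Av_\zeta w(\zeta)e(v\zeta/q),\qquad w\ll1.$$
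In particular $\sum_v\Phi(v)\ll q^{N/2}$. By the Cauchy--Schwarz inequality,
$$\|Su\|^2\ll A^{-2}+q^{N\kappa}\Av_{a,h}q^{-N/2}\sum_{v\bmod q}\Phi(v)\Big\|\Av_bT_{v+abh}u\Big\|^2.$$

Expand the square. For each $(a,b,b',h)$ the resulting term is $O(1)$. So we may discard the triples with $(a,q)>q^\eta$ or $(b'-b,q)>q^\eta$, which form a proportion $O(q^{\eps-\eta})$. Let $\Av^*$ denote the average with these triples given weight zero. Inserting the Fourier expansion of $\Phi$ gives
\begin{equation}\label{eq:shifted}
\|Su\|^2\ll q^{N\kappa}\Big(q^{\eps-\eta}+\Big|\Av\nolimits^*_{a,b,b',h,\zeta}\,w'\,\big\langle X(a(b'-b)h,\zeta)u,u\big\rangle\Big|\Big).
\end{equation}
Here $X=\bigotimes_pX_p$, and $w'=w(\zeta)e(-abh\zeta/q)$ does not depend on $b'$.

Write $X=\sum_{q_1q_2=q}Y_{q_1}\otimes Z_{q_2}$, where $Y_{q_1}=\bigotimes_{p\mid q_1}Y_p$ and $Z_{q_2}=\bigotimes_{p\mid q_2}Z_p$. There are $O(q^\eps)$ terms. We show that each contributes $O(q^{-\eta})$ to the average in \eqref{eq:shifted}. By the choice of $\kappa$, this proves the theorem.

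\emph{Step 2: the terms with $q_2\ge q^{20N\eta}$.} Fix $a,b,b'$ and put
$$\Xi=\Av_{h,\zeta}w'\,(Y_{q_1}\otimes Z_{q_2})(a(b'-b)h,\zeta).$$
We use $\|\Xi\|^{2s}\le\tr(\Xi^*\Xi)^s$ and expand the trace. It is an average over $4Ns$ integer variables of a product of local traces. For $p\mid q_1$ the local trace is $O(p^{N^2/2})$ by \eqref{eq:YZ}. For $p\mid q_2$ it is the function $F$ of Proposition \ref{prop:moments}(a). Proposition \ref{prop:box}, with modulus $q_2$, exponent $2$ and $g=q^{2\eta}$, gives
$$\|\Xi\|\ll q^{\eps+N^2/4s}\,q_2^{-1/4}\Big(q^{2\eta}+\frac{q_2^{1/2}}{H_1}\Big)^{2N}\ll q^{\eps+N^2/4s}\big(q^{-N\eta}+q^{-3/16}\big).$$
Taking $s\ge N^2/\eta$, this is $O(q^{-\eta})$.

\emph{Step 3: the terms with $q_2<q^{20N\eta}$.} Fix $b$, $h$, and the class of $b'$ modulo $q_2$. For $\xi$ modulo $q_1$ put
$$\bY(\xi)=\frac1A\sum_{b'}Y_{q_1}((b'-b)h,\xi),$$
where $b'$ runs over the retained values in the given class. The factor $Z_{q_2}$ is now independent of $b'$. By \eqref{eq:YZ}, the contribution is at most $q^\eps q_2^{1+N/2}$ times the largest value of $\Av_{a,\zeta}\|\bY(a\zeta)u\|$ over these choices.

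Apply Jensen's inequality, Proposition \ref{prop:moments}(b), and Proposition \ref{prop:box} with exponent $2t$. Since $A\ge q^{1/2t}$, we get
$$\sum_{\xi\bmod q_1}\|\bY(\xi)u\|^{2r}\le\Big\|\sum_\xi(\bY(\xi)^*\bY(\xi))^r\Big\|\le q_1^N\Av_{b_i\in[1-b,A-b]}\prod_{p\mid q_1}|f_p(b_1,\dots,b_{2r})|\ll q^{N/2+\eps}.$$

Let $\nu$ be the distribution of $a\zeta$ modulo $q_1$. Since $q_1>2AH_0$, the congruence $a\zeta\equiv a'\zeta'$ is an equality. Therefore
$$\sum_\xi\nu(\xi)^2\ll\frac1{A^2H_0^{N}}\sum_{a,a'\le A}\Big(\frac{(a,a')}{\max(a,a')}\Big)^N\ll\frac1{Aq^{N/2}}.$$
By H\"older's inequality,
$$\Av_{a,\zeta}\|\bY(a\zeta)u\|\le\Big(\sum_\xi\nu(\xi)^2\sum_\xi\|\bY(\xi)u\|^{2r}\Big)^{1/2r}\ll q^{\eps-1/4rt}.$$
Since $q_2^{1+N/2}\le q^{1/10rt}$, the contribution is $O(q^{-\eta})$.
\end{proof}

\subsection{Orthogonality along a subspace}

We return to a single prime. For a subspace $W\subset V$, let $C_W$ and $\widehat C_W$ be the orthogonal projections on a generic representation $\tau$ whose kernels are
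$$\sum_{W\subset W'\ne V}E_{W'}\tau\qquad\text{and}\qquad\sum_{0\ne W'\subset W}E_{W'}\tau,$$
respectively. Notice that $C_V=1$.

\begin{lemma}\label{lem:subspaces}
\begin{enumerate}[(a)]
\item For all $v$ and $W$ we have $(1-C_W)\,T_v\,(1-\widehat C_W)=0$.
\item There is $c_N>0$ with the following property. If a random vector $h\in W$ lies in each proper subspace of $W$ with probability at most $c_N$, then $\Av K_h\ge\frac12C_W$. Dually, $\Av\widehat K_\zeta\ge\frac12\widehat C_W$ for such a random $\zeta\in W^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $0\ne W_1\subset W_2\ne V$, and let $u_i\in\tau_i$ be fixed by $U_{W_i}$. We must show that $\varphi(v)=\langle T_vu_1,u_2\rangle$ vanishes.

It vanishes on $W_2$ by Lemma \ref{lem:mirabolic}(a). If $v\notin W_2$ and $w\in W_1$, some element of $U_{W_1}\cap U_{W_2}$ sends $v$ to $v+w$. Thus $\varphi$ is invariant under translation by $W_1$, and its Fourier transform is supported on $W_1^\perp$. But for $\zeta\in W_1^\perp$ we have $\widehat K_\zeta u_1=0$, so the Fourier transform vanishes there by \eqref{eq:fe3}. Hence $\varphi=0$.

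(b) By Lemma \ref{lem:mirabolic}(a), $K_h=K_hC_W$ for $h\in W$. Let $u=C_Wu$. Then $E_{W'}u=0$ whenever $W\subset W'\neq V$, so
$$\|u\|^2-\Av\|K_hu\|^2\le\sum_{W'\not\supset W}\operatorname{Prob}(h\in W')\|E_{W'}u\|^2\ll c_N\|u\|^2$$
by Lemma \ref{lem:mirabolic}(a) and (b). Take $c_N$ small. The dual statement has the same proof.
\end{proof}

\section{Rankin--Selberg \texorpdfstring{$L$}{L}-functions}\label{sec:global}

In this section we prove Theorem \ref{thm:main}. Implied constants may depend on $B$, and we may assume that $q$ is large. Now $G=\GL_N$, $U$ and $P$ denote algebraic groups over $\QQ$. With $\kappa$ as in Theorem \ref{thm:burgess}, put
$$N=3nm,\qquad\eta=\frac\kappa{20N},\qquad\Delta=q^\eta,\qquad c=\frac1{2N^2+2}.$$

\subsection{First reductions}

We use two standard facts. First, every local component of $\pi$ or $\pi'$ is induced from unitary discrete series twisted by characters $|\det|^z$ with $|\Re z|\le\frac12-2c$ \cite{LRS, MS}. So for $\Re s\ge1-2c$, removing the Euler factors at $q$ and at the primes up to $B$ changes $L(s,\pi\times\pi')$ by a factor $q^{o(1)}$.

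Second, Li's bound on the line $\Re s=1+\eps$ \cite{Li} and the functional equation give the convexity bound
\begin{equation}\label{eq:convexity}
L(s,\pi\times\pi')\ll\big(\mathfrak{C}\,(1+|s|)^{nm}\big)^{(1-\Re s)/2+\eps}\qquad(0\le\Re s\le1+\eps)
\end{equation}
away from poles. Here $\mathfrak{C}$ is the analytic conductor of the pair. We also use this bound for $\pi\times\widetilde\pi$ and $\pi'\times\widetilde\pi'$ at $s=1+\eps$.

Let $\Pi_1$ and $\Pi_2$ be the representations of $G(\Ad)$ unitarily induced from $N/n$ copies of $\widetilde\pi$ and from $N/m$ copies of $\pi'$. Their local components are irreducible, unitary and generic, and
$$L(s,\widetilde\Pi_1\times\Pi_2)=L(s,\pi\times\pi')^{N^2/nm}.$$

For $p\mid q$, the supercuspidal support of $\Pi_{i,p}$ consists of depth zero representations, which come from cuspidal representations of finite general linear groups. Let $\tau_{i,p}$ be the generic representation of $\GL_N(\mathbb{F}_p)$ with these as its cuspidal support. Put $\tau_i=\bigotimes_{p\mid q}\tau_{i,p}$.

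Write $q=q_0q_1$, where $q_1$ is the product of the primes at which $\tau_{1,p}$ and $\tau_{2,p}$ are disjoint. For $p\mid q_0$, the tame parameter of $\pi_p\times\pi'_p$ has inertia invariants, so its conductor exponent is at most $nm-1$. Hence $\mathfrak{C}\ll q^{nm}/q_0$. If $q_0\ge\Delta$, the theorem follows from \eqref{eq:convexity}.

From now on $q_0<\Delta$. Then $q_1>1$, so $L(s,\pi\times\pi')$ is entire. Let $p_1$ be the largest prime factor of $q_1$. It tends to infinity with $q$.

\subsection{The vectors at the primes dividing \texorpdfstring{$q$}{q}}

Let $\psi=\prod\psi_v$ be the character of $\Ad/\QQ$ with $\psi_\infty(x)=e(-x)$. For $p\mid q$ we use the character $\psi'(x)=\psi_p(x/q)$ of $\mathbb{F}_p$. This agrees with the choice in Theorem \ref{thm:burgess}. Put $d=\mathrm{diag}(q^{1-N},\dots,q^{-1},1)\in G(\QQ_p)$. The following vectors are versions of Howe vectors; compare \cite{AB}.

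\begin{lemma}\label{lem:howe}
Let $(\Pi,\tau)=(\Pi_{i,p},\tau_{i,p})$. There is a $G(\ZZ_p)$-map $u\mapsto W_u$ from $\tau$ to the $\psi_p$-Whittaker model of $\Pi$ such that $W_u(dg)=u(g)$ for $g\in G(\ZZ_p)$. If $u\in K_{e_N}\tau$, the restriction of $W_u$ to $P(\QQ_p)$ is supported on $U(\QQ_p)\,d\,P(\ZZ_p)$.
\end{lemma}

\begin{proof}
Let $I$ be the representation induced from the supercuspidal support of $\Pi$. Then $I^{\Gamma(p)}$ is induced from the cuspidal support of $\tau$. So $\tau$ occurs in $\Sigma^{\Gamma(p)}$ for some irreducible subquotient $\Sigma$ of $I$. The vector $J_\tau\in\Sigma$ is fixed by $\Gamma(p)$ and transforms by $\psi'$ under $U(\ZZ_p)$.

Regard a smooth $P(\QQ_p)$-module as a sheaf on the character group of the unipotent radical of $P$ \cite{BZ}. The section $J_\tau$ is supported on the characters that agree with $\psi'$ on integral points. These form one orbit of $\Gamma(p)\cap\GL_{N-1}$, which fixes $J_\tau$. So the image of $J_\tau$ in the stalk at $\psi'$ is non-zero. This image has the same transformation properties under the mirabolic subgroup of $\GL_{N-1}$.

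By induction, $J_\tau$ has non-zero image in the $\psi'$-Whittaker quotient of $\Sigma$. The same induction shows that on $P(\QQ_p)$ its $\psi'$-Whittaker function is supported on $U(\QQ_p)(\Gamma(p)\cap P)$. Thus $\Sigma$ is the generic subquotient of $I$, which is $\Pi$.

Translation by $d$ converts $\psi'$-Whittaker functions into $\psi_p$-Whittaker functions. The first assertion now follows from multiplicity one in $\cG$. The second follows because $K_{e_N}\tau$ is spanned by the $P(\ZZ_p)$-translates of $J_\tau$.
\end{proof}

Define $\bW_i\colon G(\QQ_p)\to\tau_{i,p}$ by $W_u(g)=\langle u,\bW_i(g)\rangle$. Then $\bW_i(gg')=\tau_{i,p}(g')^{-1}\bW_i(g)$ for $g'\in G(\ZZ_p)$. Let $\Omega$ be the set of $g\in U(\QQ_p)\backslash G(\QQ_p)$ with $e_Ng\in\ZZ_p^N$.

\begin{lemma}\label{lem:local}
After multiplying each of the maps $u\mapsto W_u$ by a positive constant, we have
\begin{equation}\label{eq:local1}
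\int_\Omega\langle T_{e_Ng}\bW_1,\bW_2\rangle|\det g|^s\,dg=\int_\Omega\|K_{e_Ng}\bW_i\|^2|\det g|^s\,dg=p^{(s-1)N(N-1)/2},
\end{equation}
\begin{equation}\label{eq:local2}
\int_\Omega\|\bW_i\|^2|\det g|^s\,dg\ll p^{(s-1)N(N-1)/2}\qquad(s\ge1).
\end{equation}
\end{lemma}

\begin{proof}
The integrands are right $G(\ZZ_p)$-invariant. Those in \eqref{eq:local1} vanish unless $g\in P(\QQ_p)G(\ZZ_p)$. By Lemma \ref{lem:howe} they are therefore supported on $U(\QQ_p)dG(\ZZ_p)$. The vector $\bW_i(d)$ is a positive multiple of $J_{\tau_{i,p}}$, and $T_{e_N}$ sends the first unit Bessel vector to the second. Since $|\det d|=p^{N(N-1)/2}$, a suitable common value of $\|\bW_i(d)\|$ gives \eqref{eq:local1}.

After removing the center, at the cost of a factor $(1-p^{-Ns})^{-1}$, the integral \eqref{eq:local2} becomes
$$\sum_u\int_{U_{N-1}\backslash\GL_{N-1}}|W_u(y)|^2|\det y|^{s-1}\,dy,$$
where $u$ runs over an orthonormal basis of $\tau_{i,p}$. As $W_u$ is fixed by $\Gamma(p)$, we have $|\det y|\le|\det d|$ on its support. So it suffices to treat $s=1$.

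For $s=1$ the inner integral is a $G(\QQ_p)$-invariant norm, by Bernstein's theorem \cite{Bernstein}. It is therefore the same for all unit vectors $u$. By \eqref{eq:local1}, the sum equals $\dim\tau_{i,p}/\operatorname{rank}K_{e_N}\ll1$.
\end{proof}

\subsection{The vectors at the other places}

Let $S$ consist of $\infty$ and the primes up to $B$ that do not divide $q$. Outside $S$ and $q$ we take normalized spherical vectors. Fix $s_0=1-c+it_0$ with $|t_0|\le1$. For Whittaker functions $W_{i,v}$ of $\Pi_{i,v}$ and $\Phi_v\in C_c^\infty(\QQ_v^N)$, put
$$Z_S(s)=\prod_{v\in S}\int_{U\backslash G}\overline{W_{1,v}}\,W_{2,v}\,\Phi_v(e_Ng)|\det g|^s\,dg.$$
We choose these data so that the following hold, uniformly in $\pi$, $\pi'$ and $s_0$.
\begin{enumerate}[(i)]
\item The $\Phi_v$ come from a fixed finite list, and are supported on $\ZZ_v^N$ for finite $v$.
\item $|Z_S(s_0)|\gg1$, and $Z_S(s)\ll_A(1+|s|)^{-A}$ for $1-2c\le\Re s\le2$ and every $A$.
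\item The analogous integrals of $|W_{i,v}|^2$, and of the contragredient Whittaker functions, against a fixed Schwartz function are $O(1)$ for $1\le s\le2$.
\end{enumerate}

This is possible by compactness. The representations $\Pi_{i,v}$ lie in finitely many families induced from discrete series. The twisting parameters $z$ lie in a compact set on which $|\Re z|\le\frac12-2c$. For Jacquet integrals of flat sections, the local Rankin--Selberg integrals converge absolutely for $\Re s>1-4c$, locally uniformly in $s$ and the parameters. At any given point they can be made non-zero. See \cite{JPSS, Jacquet} and \cite[Sections 2--3]{BP}.

By continuity, a choice that is non-zero at one point works in a neighborhood, and finitely many neighborhoods suffice. We may take the sections finite under a maximal compact subgroup. The decay in (ii) comes from the integral over the center, which is a Mellin transform of $\Phi_\infty$.

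\subsection{The global integral}

Consider the Eisenstein series induced from the cuspidal data of $\Pi_i$, along a generic line of spectral parameters through the origin. They are holomorphic at the origin \cite{Langlands}. Take the least $j$ such that the $j$th Taylor coefficient is non-zero for some flat section. This coefficient defines a non-zero map from $\Pi_i$ to the space of automorphic forms. It is injective because $\Pi_i$ is irreducible.

For $u\in\tau_i$, let $\phi_{i,u}$ be the automorphic form with the local components chosen above. In the rest of this section, $T_x$ denotes the tensor product over all $p\mid q$. The projections $K_x$, $\widehat K_\zeta$, $C_W$ and $\widehat C_W$ act on the tensor factor at $p_1$ only.

Let $u\in K_{e_N}\tau_i$. Restriction of Whittaker functions to $P(\QQ_{p_1})$ is injective \cite{Bernstein}. So by Lemma \ref{lem:howe}, the component of $\phi_{i,u}$ at $p_1$ lies in the $P(\QQ_{p_1})$-submodule compactly induced from $\psi_{p_1}$. The Jacquet modules of this submodule along the standard parabolic subgroups vanish. Hence all standard constant terms of $\phi_{i,u}$ vanish at every $g$ with $g_{p_1}\in P(\QQ_{p_1})\Gamma(p_1)$. On this set $\phi_{i,u}$ has the same Whittaker expansion as a cusp form.

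The set meets every $G(\QQ)$-orbit, by weak approximation. So the global Whittaker functional is non-zero on our realization of $\Pi_i$. We scale the realization so that the Whittaker function of $\phi_{i,u}$ is the product of the local ones.

Define $\phi_i\colon G(\QQ)\backslash G(\Ad)\to\tau_i$ by $\phi_{i,u}(g)=\langle u,\phi_i(g)\rangle$. Let $[G]=G(\QQ)\backslash G(\Ad)^1$. For $g\in[G]$, put
$$\Lambda_g=\QQ^Ng\cap(\mathbb{R}^N\times\widehat\ZZ^N).$$
Through its real component this is a lattice of covolume $1$. Through its finite component each of its vectors has a reduction modulo $q$. The same applies to the dual lattice $\Lambda_g^*$. For $R>0$ put
$$\Theta_R(g)=\sum_{x\in\Lambda_g}\Phi_\infty(x/R)\prod_{v\in S\setminus\{\infty\}}\Phi_v(x)\;T_x,\qquad I(R)=\int_{[G]}\langle\Theta_R(g)\phi_1(g),\phi_2(g)\rangle\,dg.$$

\begin{proposition}\label{prop:unfold}
For all $R>0$,
\begin{equation}\label{eq:mean}
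\int_{[G]}\sum_{\substack{x\in\Lambda_g\\|x|\le R}}\|K_x\phi_i(g)\|^2dg+\int_{[G]}\sum_{\substack{\zeta\in\Lambda^*_g\\|\zeta|\le R}}\|\widehat K_\zeta\phi_i(g)\|^2dg\ll q^\eps R^{N+\eps}.
\end{equation}
In particular $I(R)$ converges absolutely and is $O(q^\eps R^{N+\eps})$. For $\Re s>1$,
\begin{equation}\label{eq:mellin}
\int_0^\infty I(R)R^{-Ns+i\nu}\frac{dR}R=c_0\,q^{(s-1)N(N-1)/2}Z_S(s)\,L^{S,q}(s,\pi\times\pi')^{N^2/nm}.
\end{equation}
Here $L^{S,q}$ is the partial $L$-function, $c_0>0$ depends only on the measures, and $\nu\in\mathbb{R}$ comes from the central characters.
\end{proposition}

\begin{proof}
Replace the cutoff in the first integral of \eqref{eq:mean} by a smooth majorant, and take the Mellin transform in $R$ at a real point $s>1$. Unfolding the sum over $x$ gives an integral over $P(\QQ)\backslash G(\Ad)$. By right invariance under $G(\ZZ_{p_1})$ we may take $g_{p_1}\in P(\QQ_{p_1})$. The integrand then involves only the forms $\phi_{i,u}$ with $u\in K_{e_N}\tau_i$.

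The constant terms of these forms vanish there. So the unfolding of Jacquet--Shalika \cite{JS}, which is a repeated use of Parseval's identity, turns the integral into the product of the local integrals. By Lemma \ref{lem:local}, property (iii) and \eqref{eq:convexity}, this product is $O(q^{N^2\eps})$ at $s=1+\eps$. The integral in \eqref{eq:mean} increases with $R$, so the bound follows.

For the second integral, apply the automorphism $g\mapsto w\,{}^tg^{-1}w^{-1}$, where $w$ is antidiagonal with alternating signs. It preserves $U$ and $\psi$, exchanges the two kinds of mirabolic subgroups, and sends $d$ to a scalar multiple of $d$. So the same argument applies.

By \eqref{eq:T}, $|\langle T_x\phi_1,\phi_2\rangle|\le\|K_x\phi_1\|\|K_x\phi_2\|$. This bounds $I(R)$ and justifies the same unfolding for the left hand side of \eqref{eq:mellin}. The factors at $p\mid q$ are given by \eqref{eq:local1}, and the unramified factors are the local $L$-factors.
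\end{proof}

\subsection{Cancellation at the convexity length}

\begin{proposition}\label{prop:saving}
For $q^{1/2-\eta}\le R\le q$ we have $I(R)\ll R^Nq^{-\eta/3}$.
\end{proposition}

\begin{proof}
Choose a Minkowski reduced basis $b_1,\dots,b_N$ of $\Lambda_g$, with lengths $\lambda_1\le\dots\le\lambda_N$. Then $\prod\lambda_i\asymp1$ and $|\sum n_ib_i|\asymp\max|n_i|\lambda_i$. The vectors of the dual basis have lengths $\asymp1/\lambda_i$. We divide $[G]$ into two regions.

\emph{The region $\lambda_N\le\Delta^{4N+6}$.} The finite components of $\Phi$ are periodic modulo a bounded integer $M$ coprime to $q$. Put $H=\lceil q_1^{1/2-\kappa}\rceil$. In the coordinates of the reduced basis, tile $\Lambda_g$ by sets of the form $x_0+Mq_0[1,H]^N$. Each has diameter $O(Rq^{-2\kappa/3})$.

On a tile, the finite components of $\Phi$ and the factors of $T_x$ at $p\mid q_0$ are constant. By \eqref{eq:T}, the sum of the remaining factors over the tile has the same norm as a sum over a box of side $H$. So Theorem \ref{thm:burgess} applies, with modulus $q_1$. The tiles that meet the support contain $O(R^N)$ points in all. Hence
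$$\|\Theta_R(g)\|\ll R^N\big(q_1^{-\kappa}+q^{-2\kappa/3}\big)\ll R^N\Delta^{-1}.$$

A box with sides $\gg\Delta$ meets each proper subspace modulo $p_1$ in a proportion $O(\Delta^{-1}+p_1^{-1})$, which is less than $c_N$. So Lemma \ref{lem:subspaces}(b) with $W=V$ gives $\sum_{|x|\le R}K_x\gg R^N$. By \eqref{eq:mean} and the Cauchy--Schwarz inequality, this region contributes $O(q^\eps R^N\Delta^{-1})$.

\emph{The region $\lambda_N>\Delta^{4N+6}$.} There is $y=\Delta^{4j}$, with $1\le j\le N+1$, such that no $\lambda_i$ lies in $[y\Delta^{-2},y\Delta^2)$. We treat each value of $j$ separately. Let $l$ be the number of $\lambda_i$ below $y$, so that $1\le l<N$. Put $D=\lambda_1\cdots\lambda_l$, and let $W$ be the span of $b_1,\dots,b_l$ modulo $p_1$. The number $n(g)$ of terms in $\Theta_R(g)$ satisfies
$$n(g)\ll R^Ny^{l-N}/D.$$

Put $R_1=y/\Delta$ and $R_2=1/(y\Delta)$. The ball of radius $R_1$ contains a box in $\sum_{i\le l}\ZZ b_i$ with sides $\gg\Delta$ and with $\gg R_1^l/D$ points. The ball of radius $R_2$ contains a box in the annihilator of this sublattice, with sides $\gg\Delta$ and with $\gg R_2^{N-l}/D$ points. Lemma \ref{lem:subspaces}(b) gives the operator inequalities
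$$n(g)\,C_W\ll\frac1\Delta\Big(\frac R{R_1}\Big)^N\sum_{|x|\le R_1}K_x,\qquad n(g)\,\widehat C_W\ll\frac1\Delta\Big(\frac R{R_2}\Big)^N\sum_{|\zeta|\le R_2}\widehat K_\zeta.$$
By \eqref{eq:mean}, the integrals of $n(g)\|C_W\phi_2\|^2$ and $n(g)\|\widehat C_W\phi_1\|^2$ over the region are $O(q^\eps R^N\Delta^{-1})$.

Lemma \ref{lem:subspaces}(a) says that $T_x=T_x\widehat C_W+C_WT_x-C_WT_x\widehat C_W$. Hence
$$|\langle T_x\phi_1,\phi_2\rangle|\le\|\widehat C_W\phi_1\|\|K_x\phi_2\|+\|K_x\phi_1\|\|C_W\phi_2\|+\|\widehat C_W\phi_1\|\|C_W\phi_2\|.$$
Sum over $x$, integrate, and apply the Cauchy--Schwarz inequality and \eqref{eq:mean}. This region contributes $O(q^\eps R^N\Delta^{-1/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Invert the Mellin transform \eqref{eq:mellin} and move the contour to $\Re s=1-2c$. By property (ii) and \eqref{eq:convexity},
\begin{equation}\label{eq:largeR}
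I(R)\ll q^\eps R^N\big(q^{1/2}/R\big)^{2Nc}.
\end{equation}
Together with Proposition \ref{prop:unfold}, this shows that the integral in \eqref{eq:mellin} converges for $1-2c<\Re s<1+\eps/N$. So \eqref{eq:mellin} holds at $s=s_0$.

We estimate the integral there in three ranges. For $R\le q^{1/2-\eta}$ we use Proposition \ref{prop:unfold}. For $R\ge q^{1/2+\eta}$ we use \eqref{eq:largeR}. In between we use Proposition \ref{prop:saving}. Since $2Nc<1/3$, we obtain
$$\int_0^\infty|I(R)|R^{-N+Nc}\frac{dR}R\ll q^{Nc/2-Nc\eta+\eps}.$$
Since $|Z_S(s_0)|\gg1$, it follows that $|L(s_0,\pi\times\pi')|^{N^2/nm}\ll q^{N^2c/2-Nc\eta+\eps}$.

Consider the entire function $F(s)=q^{-nm(1-s)/2}L(s,\pi\times\pi')$ on the rectangle $0\le\Re s\le1-c$, $|\operatorname{Im}s|\le1$. It is $O(q^\eps)$ on the whole rectangle by \eqref{eq:convexity}. We have just shown that it is $O(q^{\eps-c\eta/3})$ on the right side. Let $\varpi>0$ be the harmonic measure of that side seen from $1/2$. It depends only on $N$. Since $\log|F|$ is subharmonic,
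$$F(1/2)\ll q^{\eps-\varpi c\eta/3}.$$
This proves the theorem with $\delta=\varpi c\eta/4$. \qed

\appendix
\section{Trace functions in boxes}\label{app:box}

In this appendix we prove Proposition \ref{prop:box}. The first step is a form of Xu's principle \cite{Xu} that moments control stratifications.

\begin{lemma}\label{lem:strata}
Let $f\colon k^D\to\mathbb{C}$ have bounded complexity. There are closed subvarieties $\mathbb{A}^D=Z_0\supset Z_1\supset\dots\supset Z_{D+1}=\emptyset$ of bounded degree, with $\operatorname{codim}Z_j\ge j$, such that for every $u\geq 2$ we have $|f|\ll p^{j/u}\|f\|_u$ on $Z_j\setminus Z_{j+1}$.
\end{lemma}

\begin{proof}
If $p$ is bounded, take $Z_1=\dots=Z_D=k^D$. Assume that $p$ is large and that $Z_j$ has been defined. We use three results from \cite[Sections 6--7]{QST}.
\begin{enumerate}[(1)]
\item A complex of bounded complexity has boundedly many perverse constituents, each of bounded complexity.
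\item The support of such a constituent has bounded degree. Outside a proper closed subset of bounded degree, the constituent is a shifted lisse sheaf of bounded rank.
\item The trace functions of geometrically irreducible perverse sheaves of bounded complexity on $\mathbb{A}^D$, pure of weight $D$ and pairwise not geometrically isomorphic, are orthonormal up to $O(p^{-1/2})$ for the average over $k^D$.
\end{enumerate}

An irreducible perverse sheaf that is not geometrically irreducible is induced from a proper extension of $k$, so its trace function on $k^D$ vanishes. Geometrically isomorphic ones have proportional trace functions. Hence $f1_{Z_j}=\sum c_it_i$, with boundedly many functions $t_i$ as in (3), whose sheaves are supported on $Z_j$.

Since $Z_j$ has $O(p^{D-j})$ points, (3) and H\"older's inequality give
$$|c_i|\ll\|f1_{Z_j}\|_2\ll p^{j/u-j/2}\|f\|_u.$$
Let $Z_{j+1}$ be the union of the supports of codimension greater than $j$ and the exceptional subsets in (2). Outside $Z_{j+1}$, each $t_i$ is zero or is, up to sign, the trace function of a lisse sheaf of weight $j$ and bounded rank. So $|t_i|\ll p^{j/2}$ there.
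\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
Let $Z\subset\mathbb{A}^D_k$ have bounded degree and codimension at least $j$. For $x\in Z(k)$, let $c_i(x)$ be the codimension in $\mathbb{A}^{D-i}$ of the fiber of $Z$ over $(x_1,\dots,x_i)$. Then $c_0\ge j$, $c_D=0$ and $c_i\ge c_{i-1}-1$. So $c_i<c_{i-1}$ for at least $j$ indices $i$.

At such an index, the hyperplane fixing the $i$th coordinate contains a component of the previous fiber. Given $x_1,\dots,x_{i-1}$, this leaves boundedly many values for $x_i$. Thus $Z(k)$ is covered by boundedly many sets, in each of which $j$ specified coordinates are determined by the earlier ones up to boundedly many choices.

Apply this to the varieties of Lemma \ref{lem:strata} for every $p\mid q$. There are $O(q^\eps)$ ways to choose, for each $p$, an index $j_p$ and one of these sets. Fix such a choice, and let $q_i$ be the product of the primes at which the $i$th coordinate is specified. Then $\prod_iq_i=\prod_pp^{j_p}$.

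Given $x_1,\dots,x_{i-1}$, the coordinate $x_i$ lies in $O(q^\eps)$ classes modulo $q_i$. These occupy a proportion $O(q^\eps(g/q_i+1/H))$ of the $i$th progression. So the contribution of this choice is
$$\ll q^\eps\prod_{p\mid q}\|f_p\|_u\prod_{i=1}^Dq_i^{1/u}\Big(\frac g{q_i}+\frac1H\Big)\le q^\eps\Big(g+\frac{q^{1/u}}H\Big)^D\prod_{p\mid q}\|f_p\|_u.\qedhere$$
\end{proof}

\end{document}
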